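\documentclass[11pt]{article}
\usepackage{times,fullpage,amssymb,amsmath,amsthm}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\nnz}{\mathrm{nnz}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{property}{Property}
\newtheorem{fact}{Fact}
\newtheorem{remark}{Remark}

\begin{document}

\title{Optimal Oblivious Subspace Embeddings for $\ell_p$, $1<p<\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An oblivious subspace embedding replaces a matrix $M\in\R^{n\times d}$ by $\Pi M$, where $\Pi$ is independent of $M$, so that a norm of $\Pi Mx$ approximates $\norm{Mx}_p$ for all $x$. We show that for every $1<p<\infty$, distortion $1+\eps$ is attainable in input-sparsity time, and we determine the optimal number of rows up to a constant factor. It is
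\[
\Theta\big(\min\{n,\ n^{1-2/p}d/\eps^2\}\big)\ \text{ for } p>2,
\qquad
\Theta\big((d/\eps^p)^{1/(p-1)}\big)\ \text{ for } 1<p<2,
\]
provided $d\ge\poly(\eps^{-1}\log n)$ in the first case and $n\ge\poly(d/\eps)$ in the second. For $p\ne2$, earlier embeddings of comparable speed and dimension had distortion $\poly(d)$. We also obtain the optimal trade-off between dimension and large distortion.

The lower bound for $p>2$ holds for all linear sketches of $M$ and all estimators. The lower bound for $p<2$ holds for all target norms, and shows that norms need polynomially more rows than the median estimator. As an application, $(1+\eps)$-approximate $\ell_p$-regression reduces, obliviously and in one round of communication, to a small convex program.
\end{abstract}

\section{Introduction}

An \emph{oblivious subspace embedding} for $\ell_p$ is a random matrix $\Pi\in\R^{r\times n}$, together with a norm $N$ on $\R^r$, such that for each fixed $M\in\R^{n\times d}$, with probability at least $0.9$,
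\begin{equation}\label{eq:def}
\norm{Mx}_p\le N(\Pi Mx)\le\kappa\norm{Mx}_p\qquad\forall x\in\R^d.
\end{equation}
We let $N$ be a seminorm and depend on $\Pi$, but neither may depend on $M$. The parameters of interest are the dimension $r$, the distortion $\kappa$, and the time to form $\Pi M$. Two features make such maps useful. Since $\Pi$ is linear and oblivious, sketches of parts of the data can be added. Since $N$ is a norm, a convex problem about $M$ remains convex after sketching.

For $p=2$ the picture is well understood. Following Sarl\'os \cite{Sarlos}, Clarkson and Woodruff \cite{CW} obtained distortion $1+\eps$ in time $O(\nnz(M))+\poly(d/\eps)$, where $\nnz(M)$ counts the nonzero entries of $M$; see also \cite{MM,NN13}. The optimal dimension is $\Theta(\min\{n,d/\eps^2\})$ \cite{NN14}.

For $1\le p<2$, Sohler and Woodruff \cite{SW} and Meng and Mahoney \cite{MM} used stable random variables to get $\poly(d)$ dimension and distortion. Woodruff and Zhang \cite{WZ} replaced these by exponential random variables. This lowered the distortion of sparse embeddings, and gave an embedding for $p>2$, into $\ell_\infty$, with about $n^{1-2/p}\poly(d)$ rows and distortion $\poly(d)$. Wang and Woodruff \cite{WW} then proved that for $1\le p<2$ and $N=\norm{\cdot}_p$, a distortion of $\tilde\Omega(d^{1/p})$ is unavoidable with $\poly(d)$ rows, and matched this up to logarithms. For $p=1$, exponentially many rows give distortion $1+\eps$ \cite{LWY}.

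Accuracy $1+\eps$ is available at smaller size if part of the definition is dropped. Row sampling \cite{CP} is not oblivious, and its turnstile version for $p\le2$ \cite{MO} decodes a sample from the whole sketch. The median of a stable sketch \cite{Indyk,BIPRW} needs $\tilde\Theta(d/\eps^2)$ rows for $p<2$ \cite{LWW}, but is not convex. For $p>2$, the high-probability sketch of Ganguly and Woodruff \cite{GW} is accurate on a net of the subspace with $\tilde O(n^{1-2/p}d/\eps^2)$ rows, again with a non-convex estimator. For $1<p<2$, Li, Lin and Woodruff \cite{LLW} map into $\ell_q$ with $q<p$. Their matrix is dense and bounds the dilation of only one vector.

We ask whether $\ell_p$ admits embeddings in the full sense of \eqref{eq:def} that are as accurate and as fast as those for $\ell_2$, and how many rows they need.

\subsection{Our Results}

We answer both questions for all $1<p<\infty$. Throughout, $n\ge3$, $d\le n$, and constants depend only on $p$.

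\begin{theorem}\label{thm:main}
For $0<\eps\le1$, the least dimension of an embedding with distortion $1+\eps$ is
\begin{enumerate}
\item $\Theta(\min\{n,\ n^{1-2/p}d/\eps^2\})$, if $p>2$ and $d\ge(\eps^{-1}\log n)^C$;
\item $\Theta((d/\eps^p)^{1/(p-1)})$, if $1<p<2$ and $n\ge(2d/\eps)^C$.
\end{enumerate}
In both cases it is attained by a matrix that can be applied to $M$ in expected time $O(\nnz(M))+\poly(d\eps^{-1}\log n)$.
\end{theorem}

Theorem~\ref{thm:main} follows from Theorems~\ref{thm:big-upper}--\ref{thm:small-lower}, which give more.

\begin{itemize}
\item For $p>2$ and $n\ge(2d/\eps)^C$, our matrix has at most two nonzero entries per column, and $N$ is a fixed, explicit norm. The lower bound applies to arbitrary linear measurements of $M$ and arbitrary decoders: $\Omega(\min\{nd,\ n^{1-2/p}d^2/\eps^2\})$ measurements are needed.

\item For $1<p<2$ the target is $\ell_1$, and no other norm does better. Since $1/(p-1)>1$ and $p/(p-1)>2$, norms need polynomially more rows than the median, both in $d$ and in $1/\eps$.

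\item The bounds extend to large distortion. With $r\ge Cd$ rows the optimal distortion is $1+\Theta(\Delta)$, where
\[
\Delta=n^{1/2-1/p}\sqrt{d/r}\quad(p>2),\qquad\qquad \Delta=d^{1/p}/r^{1-1/p}\quad(1<p<2).
\]
The first case assumes $r\le cn$ and $d\ge(\log n/\min\{\Delta,1\})^C$. The second assumes $n\ge Cr^{6/(2-p)}$. At $p=2$ both formulas give the Euclidean rate $\sqrt{d/r}$.
\end{itemize}

\begin{table}[t]
\centering\small
\begin{tabular}{|c|l||c|c|c|}
\hline
 & & Dimension & Distortion & Estimator\\
\hline
$p>2$ & \cite{WZ} & $n^{1-2/p}\poly(d\log n)$ & $\poly(d)$ & $\ell_\infty$\\
 & \cite{GW} & $\tilde O(n^{1-2/p}d/\eps^2)$ & $1+\eps$, on a net & not convex\\
 & This paper & $\Theta(\min\{n,n^{1-2/p}d/\eps^2\})$ & $1+\eps$ & explicit norm\\
\hline
$1<p<2$ & \cite{WW} & $\tilde O(d)$ & $\tilde O(d^{1/p})$ & $\ell_p$\\
 & \cite{LLW} & $\tilde O(d/\poly(\eps))$ & $1+\eps$, one-sided & $\ell_q$\\
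 & This paper & $\Theta((d/\eps^p)^{1/(p-1)})$ & $1+\eps$ & $\ell_1$\\
\hline
\end{tabular}
\caption{Oblivious sketches for subspaces of $\ell_p^n$. Our bounds are for the ranges in Theorem~\ref{thm:main}.}
\end{table}

The upper bounds hold for all $n,d,\eps$, but we do not prove tightness outside the stated ranges. For $p>2$ and smaller $d$, the gap is a factor $\poly(\eps^{-1}\log n)$. The lower bounds concern embeddings, and unconstrained regression may admit smaller sketches.

\subsection{Our Techniques}

For $p>2$ we keep the sketch of \cite{Andoni,WZ} essentially as it is: rescale each coordinate $y_i$ by a variable $D_i$ with tail $x^{-p}$, as in precision sampling \cite{AKO}, and hash. What changes is the norm. The maximum of $|D_iy_i|$ rests on one coordinate, and so cannot be accurate on a whole subspace. We instead write
\[
|u|^p=\alpha(u)+\E\,\beta(D_iu),
\]
where $\alpha$ and $\beta$ are both \emph{convex} and vanish near zero. Their vanishing near zero suppresses the noise from hashing. Moreover $\beta$ grows only linearly, so outliers of $D$ have little effect. We therefore sketch both $y$ and $Dy$, and use the Orlicz-type norm built from $\alpha$ and $\beta$. As in \cite{CW}, large and small coordinates are analysed separately. The lower bound extends the Gaussian-plus-spike instance of \cite{LW,GW} to matrices. We resample the input inside the kernel of the sketch, and query the direction of the change.

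For $p<2$, mapping $\ell_p$ into $\ell_1$ by stable variables is classical \cite{JS,Pisier,Schechtman}, and standard tools handle the dense matrix. Our contribution to the upper bound is a coupling. On a fixed subspace, a dense stable matrix can be simulated in input-sparsity time, to any inverse polynomial accuracy.

The lower bound for $p<2$ is the most delicate argument, because nothing is known about $N$. For large distortion we adapt the column-histogram idea of \cite{WW}. For distortion near $1$ we feed the sketch a Gaussian vector with sparse heavy-tailed spikes. The estimator must respond to a rescaling of the Gaussian part by $1+O(\eps)$. By log-concavity, this response forces it to overreact to a spike in some coordinates. Log-concavity also shows that two different spikes cannot both be responsible for a failure. The probabilities of these overreactions therefore add up, and their sum is too large unless $\eps=\Omega(\Delta)$.

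\section{Preliminaries}

We write $M^i$ for the $i$-th row of $M$, and $u_+=\max\{u,0\}$. Logarithms are natural. We fix a $d$-dimensional subspace $E$ containing the column space of $M$.

\subsection{Well-Conditioning of a Matrix}

\begin{lemma}\label{lem:lewis}
There is $A\in\R^{n\times d}$ with column space $E$ such that $\norm{x}_2\le\norm{Ax}_p$ for all $x$, and $\sum_i\norm{A^i}_2^p\le d^{\max\{1,p/2\}}$.
\end{lemma}
\begin{proof}
Lewis \cite{Lewis} gives a basis with $\norm{x}_2^2=\sum_i\norm{A^i}_2^{p-2}\ip{A^i,x}^2$ for all $x$, the sum being over nonzero rows. Taking traces, $\sum_i\norm{A^i}_2^p=d$. For $p\le2$, Cauchy--Schwarz gives $\norm{x}_2^2\le\norm{x}_2^{2-p}\norm{Ax}_p^p$, as required. For $p>2$, H\"older's inequality gives $\norm{x}_2^2\le d^{1-2/p}\norm{Ax}_p^2$, and we multiply $A$ by $d^{1/2-1/p}$.
\end{proof}

The basis $A$ appears only in the analysis. Note that $|y_i|\le\norm{A^i}_2\norm{y}_p$ for $y\in E$.

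\subsection{Oblivious Subspace Embeddings}

A \emph{CountSketch} $S\in\R^{R\times n}$ has in column $i$ one random sign $s_i$, placed in a uniformly random row $h(i)$, with all choices independent. It satisfies $\norm{Sz}_1\le\norm{z}_1$ and $\E\norm{Sz}_2^2=\norm{z}_2^2$. A fixed set $H$ is hashed injectively with probability at least $1-|H|^2/R$.

If $R\ge Cd^2$, then with probability $0.99$ we have $\norm{Sy}_2=(1\pm\frac12)\norm{y}_2$ for all $y\in E$ \cite{MM,NN13}. Composing with a Gaussian matrix gives the same guarantee with $O(d)$ rows, in time $O(\nnz(M))+\poly(d)$.

\subsection{Distributions}

\paragraph{Pareto and stable variables.}
A \emph{Pareto} variable $D_i$ has $\Pr[D_i>x]=x^{-p}$ for $x\ge1$. Thus $\Pr[D_ia>x]\le(a/x)^p$ for all $a\ge0$ and $x>0$. Integrating, for $0<q<p$,
\begin{equation}\label{eq:pareto}
\E(D_ia-x)_+\le\frac{a^px^{1-p}}{p-1},\qquad
\E\big[(D_ia)^q\,\mathbf 1_{D_ia>x}\big]\le\frac{p}{p-q}\,a^px^{q-p}.
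\end{equation}
For $1<p<2$, independent symmetric \emph{$p$-stable} variables satisfy $\sum_iy_i\theta_i\sim\norm{y}_p\theta$ and $\Pr[|\theta|>T]=O(T^{-p})$. Hence $\mu=\E|\theta|$ is finite, and $\E[\theta^2\mid|\theta|\le T]=O(T^{2-p})$ for $T\ge1$.

\paragraph{Concentration.}
We use Bernstein's inequality for bounded and for subexponential summands \cite{Vershynin}. We also use the Chernoff bound: a sum of independent terms in $[0,a]$ with mean at most $m$ exceeds $2m$ with probability at most $e^{-m/(3a)}$. The next fact is symmetrization followed by contraction \cite[Lemma 6.3, Theorem 4.12]{LT}.

\begin{fact}\label{fact:contraction}
Let $X_i$ be independent integrable vectors in $\R^d$, let $s_i$ be independent random signs, and let $\phi$ be $\nu$-Lipschitz with $\phi(0)=0$. Then
\[
\E\sup_{\norm{x}_2\le1}\Big|\sum_i\big(\phi(\ip{X_i,x})-\E\phi(\ip{X_i,x})\big)\Big|\le4\nu\,\E\Big\|\sum_is_iX_i\Big\|_2.
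\]
\end{fact}

\paragraph{Gaussians and log-concavity.}
The letters $g,g'$ denote independent standard Gaussian variables or vectors. Let $\Lambda$ be bounded, even and log-concave, and let $Z$ be a centered Gaussian vector. By Pr\'ekopa's theorem \cite{Prekopa}, $z\mapsto\E\Lambda(Z+z)$ is even and log-concave, and so is largest at $0$. In particular, adding independent noise to $Z$ cannot increase $\E\Lambda(Z)$.

\begin{lemma}\label{lem:logconcave}
Let $\rho$ be even and log-concave with values in $[0,1]$, and let $0<c\le1$.
\begin{enumerate}
\item Suppose $\rho$ is defined on $\R$ and $\E\rho(sg)\ge c$ for some $s>0$. Then for every $\omega>0$, the function $\varphi(u)=\E\rho(u+\omega g)$ satisfies $-\varphi''(0)\le O_c(1/(\omega s))$.
\item Suppose $\rho$ is defined on $\R^2$, $\E\rho(g,0)\ge c$ and $\E\rho(0,g')\ge c$. Then $\E\rho(g,g')\ge c^3/72$.
\end{enumerate}
\end{lemma}
\begin{proof}
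For item 1, $\rho(u)$ is nonincreasing in $|u|$ and $\Pr[|g|<c/2]\le c/2$. So $\rho(b)\ge c/2$ for $b=cs/2$. For $|u|\le b$, log-concavity gives $\rho(u)\ge\rho(0)(c/2)^{|u|/b}$. Hence $0\le\rho(0)-\rho(u)\le O_c(|u|/s)$, and this bound is trivial for $|u|>b$. Differentiating the Gaussian density,
\[
-\varphi''(0)=\omega^{-2}\,\E\big[(g^2-1)(\rho(0)-\rho(\omega g))\big]\le\omega^{-2}\,O_c(\omega/s)\,\E|g|^3.
\]
For item 2, the same first step gives $\rho\ge c/2$ at $(\pm c/2,0)$ and $(0,\pm c/2)$. So $\rho\ge c/2$ on their convex hull. The hull contains $[-c/4,c/4]^2$, which has Gaussian measure at least $(c/6)^2$.
\end{proof}

\paragraph{Conventions.}
We count arithmetic operations over the reals, with unit cost for sampling from the distributions above. Columns of $\Pi$ are generated when needed, and we do not charge for initializing the output to zero. The constants $C,c>0$ may change from line to line. Parameters introduced in a section, or in a lower bound, are local to it.

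\section{$p$-norm with $p>2$}\label{sec:big}

\subsection{Algorithm}

The construction has parameters $\eps\in[1/n,1]$ and $m\in[1,n]$. For distortion $1+O(\eps)$ we will take $m=n^{1-2/p}$.

\paragraph{The norm.}
Let $C_1$ be a large constant, and set
\[
L=\eps^{-1}d^{\frac{p-2}{2p-2}},\qquad k=C_1\eps^{-2}Ld\log n,\qquad\tau=k^{-1/p},\qquad\nu=(p-1)\tau^{p-1}=\frac{p-1}{k\tau}.
\]
Define the even convex functions
\[
\alpha(u)=\big(|u|^p-\tau^p-p\tau^{p-1}(|u|-\tau)\big)\mathbf 1_{|u|>\tau},\qquad\beta(u)=\nu(|u|-\tau)_+.
\]
For a pair of vectors let $\Psi(z,z')=\sum_i\alpha(z_i)+\sum_i\beta(z'_i)$. Our norm is
\[
\norm{(z,z')}_\Psi=\inf\{\lambda>0:\Psi(z/\lambda,z'/\lambda)\le1\}.
\]
We write $\norm{z}_\alpha=\norm{(z,0)}_\Psi$ and $\norm{z'}_\beta=\norm{(0,z')}_\Psi$.

\paragraph{The first block.}
Let
\[
\sigma=\frac{\eps}{\sqrt{d+k^{2/p}\log n}},\qquad j=\Big\lceil\frac{d}{\log n}\Big\rceil,\qquad U=20j\log n,\qquad\eta=\frac{\sigma}{\sqrt U},
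\]
and let $R_1=\lceil m/\sigma^2\rceil$ and $R_0=\lceil Cd^p/\eta^{2p}\rceil$. Take a CountSketch $S_1$ with $\max\{R_0,R_1\}$ rows. If $R_1\ge R_0$, put $\Pi_1=S_1$ and $J=I$. Otherwise put $\Pi_1=GS_1$ and $J=G^T$, where $G$ has $R_1$ rows and independent $\mathcal N(0,1/R_1)$ entries.

\paragraph{The second block.}
If $p\tau^{p-2}m\le\eps$, we omit this block and set $D=0$. Otherwise $k\le pmk^{2/p}/\eps$. In that case let $D$ be diagonal with independent Pareto entries, and put $\Pi_2=S_2D$. Here $S_2$ is a CountSketch with
\[
R_2=\big\lceil C_3\,mk^{2/p}(\eps^{-1}\log n)^{2p+1}\big\rceil
\]
rows, for a large constant $C_3$.

In both blocks, a CountSketch with at least $n$ rows is replaced by the identity, for which the claims about hashing below are trivial. The embedding is
\[
\Pi y=(\Pi_1y,\Pi_2y),\qquad N(z,z')=\norm{(Jz,z')}_\Psi.
\]

\subsection{Analysis}

\begin{theorem}\label{thm:big-upper}
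Let $p>2$ and $0<\eps\le1$. There is an embedding with distortion $1+\eps$ and
\[
O\big(n^{1-2/p}\,(d/\eps^2+(\eps^{-1}\log n)^C)\big)
\]
rows, for which $\Pi M$ is computed in time $O(\nnz(M))+\poly(d\eps^{-1}\log n)$. If $n\ge(2d/\eps)^C$, then $\Pi$ has at most two nonzero entries per column.

For $\kappa\ge1$ there is an embedding with distortion $4\kappa$ and $O((1+n^{1-2/p}/\kappa^2)(d+\log^Cn))$ rows, computed in time $O(\nnz(M))+\poly(d\log n)$.
\end{theorem}

\begin{property}\label{prop:psi}
For $u\in\R$, a Pareto variable $D_i$ and a vector $z$:
\begin{enumerate}
\item $\alpha(u)+\E\beta(D_iu)=|u|^p$, and $0\le|u|^p-\alpha(u)\le p\tau^{p-2}u^2$;
\item $\norm{z}_\alpha\le\min\{\norm{z}_2,\norm{z}_\infty/\tau\}$, and $\norm{z}_\beta\le\min\{\nu\norm{z}_1,\norm{z}_\infty/\tau\}$.
\end{enumerate}
\end{property}
\begin{proof}
If $|u|\le\tau$, then $\E\beta(D_iu)=\nu\int_\tau^\infty(|u|/x)^p\,dx=|u|^p$. If $|u|>\tau$, then
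\[
\E\beta(D_iu)=\nu\Big(\frac{p|u|}{p-1}-\tau\Big)=\tau^p+p\tau^{p-1}(|u|-\tau).
\]
Both expressions are at most $p\tau^{p-2}u^2$ in their ranges. Item 2 holds because $\alpha(u)\le|u|^p$, $\beta(u)\le\nu|u|$, and both functions vanish on $[-\tau,\tau]$.
\end{proof}

Define the norm $\norm{y}_*=\max\{\norm{y}_p,\norm{y}_2/\sqrt m\}$, and let $B=\{y\in E:\norm{y}_*\le1\}$.

Write $z\approx_\alpha z'$ if, after padding with zeros, some signed permutation of $z$ is within $O(\eps)$ of $z'$ in $\norm{\cdot}_\alpha$. Define $\approx_\beta$ in the same way. These relations can be chained a constant number of times. The norm $\norm{\cdot}_\Psi$ is invariant under signed permutations of either half, so replacing the halves by related vectors changes it by $O(\eps)$.

\subsubsection{The First Block}

\begin{lemma}\label{lem:noise}
Let $W$ be a random linear map from $E$ to $\R^{n'}$, where $d\le n'\le n$. Suppose that
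\[
\Pr\big[|\ip{f,Wy}|>C\sigma\sqrt U\big]\le2e^{-U}
\]
for each $y\in B$ and each Euclidean unit vector $f$. Then with probability $0.99$, $\norm{Wy}_\alpha=O(\eps)$ for all $y\in B$.
\end{lemma}
\begin{proof}
Take a $\frac12$-net of $B$ of size at most $5^d$. For each set of $j$ coordinates, take a $\frac12$-net of the unit sphere supported there, giving at most $(5n)^j$ vectors in all. Since $2\cdot5^d(5n)^je^{-U}\le0.01$, the assumed bound holds for all pairs of net points with probability $0.99$.

Then for every $y\in B$, the $j$ largest entries of $Wy$ have Euclidean norm at most $4C\sigma\sqrt U$. Every other entry is at most $4C\sigma\sqrt{U/j}$ in magnitude. By Property~\ref{prop:psi},
\[
\norm{Wy}_\alpha=O\big(\sigma\sqrt{d+\log n}+\sigma k^{1/p}\sqrt{\log n}\big)=O(\eps).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:first}
With probability $0.96$, $J\Pi_1y\approx_\alpha y$ for all $y\in B$.
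\end{lemma}
\begin{proof}
Let $H=\{i:\norm{A^i}_2>\eta\}$. By Lemma~\ref{lem:lewis}, $|H|\le d^{p/2}/\eta^p$, so $S_1$ hashes $H$ injectively with probability $0.99$. Split $y=y_H+y'$, where $y_H$ is the restriction of $y$ to $H$. Then $S_1y_H$ is a signed permutation of $y_H$. Also $\norm{y'}_\infty\le\eta\le\eps\tau$, so $\norm{y'}_\alpha\le\eps$.

For a unit vector $f$, the sum $\ip{f,S_1y'}=\sum_if_{h(i)}s_iy'_i$ has independent symmetric terms bounded by $\eta$. Its variance is at most $m/R_1\le\sigma^2$. By Bernstein's inequality it is $O(\sigma\sqrt U+\eta U)=O(\sigma\sqrt U)$, except with probability $2e^{-U}$. Lemma~\ref{lem:noise} applies to $y\mapsto S_1y'$, and so $S_1y\approx_\alpha y$ on $B$.

It remains to treat $G$, if it is present. With probability $0.99$ we have $\norm{S_1y}_2\le2\sqrt m$ on $B$. Fix such an $S_1$. Then $\ip{f,(G^TG-I)S_1y}$ is an average of $R_1$ independent centered variables of subexponential norm $O(\sqrt m)$. Since $U\le20R_1$, it is $O(\sqrt{mU/R_1})=O(\sigma\sqrt U)$, except with probability $2e^{-U}$. Apply Lemma~\ref{lem:noise} once more.
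\end{proof}

\subsubsection{The Second Block}

Assume this block is present. We first control the outliers of $Dy$. Let
\[
X(y)=\nu\sum_i(|D_iy_i|-L\tau)_+.
\]

\begin{lemma}\label{lem:excess}
For $y\in B$ we have $\E X(y)\le\eps$. Moreover $\E\sup_{y\in B}X(y)=O(\eps)$.
\end{lemma}
\begin{proof}
By \eqref{eq:pareto}, $\E X(y)\le L^{1-p}\le\eps$. Each $y\in B$ equals $Ax$ with $\norm{x}_2\le1$, so only rows with $D_i\norm{A^i}_2>L\tau$ contribute to $X(y)$. Let $X_i=D_iA^i$ for these rows, and $X_i=0$ otherwise. By Fact~\ref{fact:contraction}, \eqref{eq:pareto} and Lemma~\ref{lem:lewis},
\[
\E\sup_{y\in B}|X(y)-\E X(y)|\le4\nu\Big(\sum_i\E\norm{X_i}_2^2\Big)^{1/2}
=O\Big(\tau^{p-1}\sqrt{d^{p/2}(L\tau)^{2-p}}\Big)=O\Big(\sqrt{d^{p/2}L^{2-p}/k}\Big).
\]
This is $O(\eps)$, because $k\ge Ld/\eps^2$ and $L^{p-1}\ge d^{p/2-1}$.
\end{proof}

What remains after removing the outliers is bounded, and concentrates well enough for a net argument.

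\begin{lemma}\label{lem:clipped}
Fix $y\in B$, and let $z$ be $Dy$ with its entries clipped to $[-L\tau,L\tau]$. Except with probability $5n^{-10d}$,
\[
\Big|\sum_i\big(\beta(z_i)-\E\beta(z_i)\big)\Big|\le\eps\qquad\text{and}\qquad S_2z\approx_\beta z.
\]
\end{lemma}
\begin{proof}
The terms $\beta(z_i)$ are independent, lie in $[0,(p-1)L/k]$, and have total mean at most $1$. By Bernstein's inequality, the first claim fails with probability at most $2e^{-c\eps^2k/L}\le2n^{-10d}$.

For the second claim, let $\theta=\eps\tau/(C_2\log n)$ for a large constant $C_2$, and let $K=\theta^{-p}=k(C_2\eps^{-1}\log n)^p$. Taking $C_3$ large compared with $C_2$ gives
\[
R_2\ge16K^2/k,\qquad R_2\ge C_2\,m\log n/(\eps\tau)^2.
\]
Split $z=z'+z''$, where $z'$ holds the entries of magnitude at most $\theta$.

\emph{Small entries.} We have $\norm{z'}_\beta\le\eps$. Let $f\in\{0,\pm1\}^{R_2}$ have $d$ nonzero entries. Over the choice of both $D$ and $S_2$, the quantity $\ip{f,S_2z'}$ is a sum of independent symmetric terms bounded by $\theta$. Its variance is $O(dm/R_2)$, since $\E D_i^2=O(1)$. Hence
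\[
\Pr[\ip{f,S_2z'}\ge d\eps\tau]\le\exp\big(-cd\min\{\eps^2\tau^2R_2/m,\ \eps\tau/\theta\}\big)\le n^{-12d}.
\]
There are at most $(2n)^d\le n^{2d}$ choices of $f$. So, except with probability $n^{-10d}$, the $d$ largest entries of $S_2z'$ have $\ell_1$-norm at most $d\eps\tau$, and the others are at most $\eps\tau$ in magnitude. Then $\norm{S_2z'}_\beta\le\nu d\eps\tau+\eps=O(\eps)$.

\emph{Large entries.} By \eqref{eq:pareto}, $\E\norm{z''}_1\le2K\theta$, and $K\theta\ge k\tau$. By the Chernoff bound, $\norm{z''}_1\le4K\theta$ except with probability $e^{-2k/(3L)}\le n^{-10d}$. Fix such a $D$. Then $z''$ has at most $4K$ nonzero entries.

Hash these entries one at a time, and let $w$ be the part of $z''$ consisting of entries that land in an occupied row. Each does so with conditional probability at most $4K/R_2$. Thus $\norm{w}_1$ is stochastically dominated by a sum of independent terms in $[0,L\tau]$, with mean at most $16K^2\theta/R_2\le\eps k\tau$. Except with probability $e^{-\eps k/(3L)}\le n^{-10d}$, we get $\norm{w}_1\le2\eps k\tau$. Then $\norm{w}_\beta$ and $\norm{S_2w}_\beta$ are $O(\eps)$. Finally, $S_2(z''-w)$ is a signed permutation of $z''-w$.
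\end{proof}

\begin{lemma}\label{lem:second}
With probability $0.97$, every $y\in B$ satisfies $\Psi(y,Dy)=\norm{y}_p^p\pm O(\eps)$ and $\Pi_2y\approx_\beta Dy$.
\end{lemma}
\begin{proof}
If the block is omitted, this follows from Property~\ref{prop:psi}, since $p\tau^{p-2}\norm{y}_2^2\le\eps$. Otherwise take an $n^{-3}$-net of $B$ of size at most $n^{4d}$. Each of the following events has probability at least $0.99$:
\begin{itemize}
\item[$\mathcal E_1$:] $\sup_{y\in B}X(y)=O(\eps)$;
\item[$\mathcal E_2$:] the conclusions of Lemma~\ref{lem:clipped} hold at every net point;
\item[$\mathcal E_3$:] $\sum_iD_i=O(n)$.
\end{itemize}
At a net point, $\sum_i\beta(D_iy_i)=\sum_i\beta(z_i)+X(y)$, and $\nu\norm{Dy-z}_1=X(y)$. Since $S_2$ does not increase $\ell_1$-norms, $\mathcal E_1$, $\mathcal E_2$ and Lemma~\ref{lem:excess} give
\[
\sum_i\beta(D_iy_i)=\sum_i\E\beta(D_iy_i)\pm O(\eps),\qquad S_2Dy\approx_\beta Dy.
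\]
Now move from a net point to any $y\in B$ within distance $n^{-3}$. By $\mathcal E_3$, the vectors $Dy$ and $S_2Dy$ change by $O(n^{-2})=O(\eps)$ in $\ell_1$. The sum of expectations also changes by $O(\eps)$. As $\nu\le p-1$, both statements extend to all of $B$. Adding $\sum_i\alpha(y_i)$ and using Property~\ref{prop:psi} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:big-upper}]
Assume the conclusions of Lemmas~\ref{lem:first} and~\ref{lem:second}, which hold together with probability $0.93$. Then $N(\Pi y)=\norm{(y,Dy)}_\Psi\pm O(\eps)$ on $B$. Since $\Psi$ is convex and $\Psi(0)=0$, we obtain
\begin{equation}\label{eq:two}
N(\Pi y)\le1+O(\eps)\ \text{ for } y\in B,\qquad N(\Pi y)\ge1-O(\eps)\ \text{ for } y\in B\text{ with }\norm{y}_p=1.
\end{equation}
Let $\gamma=(p-2)^2/(p(p-1))>0$. Our choice of $k$ gives $k^{2/p}=O(d^{1-\gamma}(\eps^{-1}\log n)^3)$. Since $d^{1-\gamma}Y\le d+Y^{1/\gamma}$ for all $Y>0$,
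\[
R_1+R_2=O\big(m\,(d/\eps^2+(\eps^{-1}\log n)^C)\big).
\]
The CountSketches take time $O(\nnz(M))$. The matrix $G$ is present only if $R_1<R_0=\poly(d\eps^{-1}\log n)$, and is then applied in time $\poly(d\eps^{-1}\log n)$.

For the first statement take $m=n^{1-2/p}$. Then $\norm{\cdot}_*=\norm{\cdot}_p$, and \eqref{eq:two} gives the result after rescaling $\eps$ and $N$. If the rescaled $\eps$ is below $1/n$, the identity matrix suffices. If $n\ge(2d/\eps)^C$, then $R_1\ge m\ge R_0$, so $G$ is absent.

For the second statement take $m=\max\{1,n^{1-2/p}/\kappa^2\}$, and let $\eps$ be a small constant. Append a Euclidean embedding $\Pi_3$ with $O(d)$ rows, and use the estimate $\max\{N(\Pi y),\norm{\Pi_3y}_2/\sqrt m\}$. By \eqref{eq:two}, it lies in $[\frac12,2]$ for all $y\in E$ with $\norm{y}_*=1$. Finally, $\norm{y}_p\le\norm{y}_*\le\kappa\norm{y}_p$.
\end{proof}

\subsection{A Matching Lower Bound}

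\begin{theorem}\label{thm:big-lower}
Let $p\ge2$, $d\ge2$ and $s\le cnd$. Let $\mathcal L:\R^{n\times d}\to\R^s$ be a random linear map, with an arbitrary decoder $F$. Suppose that for each $M$, with probability at least $0.9$,
\[
\norm{Mx}_p\le F(\mathcal L(M),x)\le\kappa\norm{Mx}_p\qquad\forall x\in\R^d.
\]
Then $\kappa\ge1+c\,n^{1/2-1/p}d/\sqrt s$.
\end{theorem}

An embedding with $r$ rows is the special case $s=rd$.

\begin{proof}
We construct two matrices with the same sketch, and a query on which they differ.

\emph{The input.} Let $i\in[n]$ be uniform. Let $G\in\R^{n\times(d-1)}$ be a standard Gaussian matrix with row $i$ set to zero, and let $v\sim\mathcal N(0,\omega^2I_{d-1})$. We will let $\omega\to\infty$. Put
\[
M=[\,e_i\mid G+e_iv^T\,].
\]

\emph{The kernel.} Restrict $\mathcal L$ to matrices with zero first column, which we identify with $\R^{n\times(d-1)}$. Let $P$ be the orthogonal projection onto the orthogonal complement of its kernel. The traces of the $n$ quadratic forms $q\mapsto\norm{P(e_iq^T)}_F^2$ sum to at most $s$. So with probability at least $0.9$, the form for our index $i$ has trace at most $10s/n$. Call $i$ \emph{good} in this case.

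For good $i$, the form has $h=\lceil(d-1)/2\rceil$ orthonormal eigenvectors $q_1,\dots,q_h$ with eigenvalues $\lambda_j\le40s/(nd)\le\frac12$. The matrices $K_j=(I-P)(e_iq_j^T)$ lie in the kernel. Row $i$ of $K_j$ is $(1-\lambda_j)q_j^T$, and $\ip{K_j,K_l}=(1-\lambda_j)\mathbf 1_{j=l}$. With row $i$ removed, the $K_j$ are therefore still orthogonal, with squared norms $\lambda_j(1-\lambda_j)$. Rescaling, we obtain kernel elements
\[
\sigma_je_iq_j^T+W_j,\qquad\sigma_j\ge\sigma:=\sqrt{nd/(80s)},
\]
where the $W_j$ vanish on row $i$ and the nonzero $W_j$ are orthonormal. Explicitly, $\sigma_j=\sqrt{(1-\lambda_j)/\lambda_j}$ if $\lambda_j>0$. If $\lambda_j=0$, we take $\sigma_j=\sigma$ and $W_j=0$.

\emph{Resampling.} Let $z_j=\ip{G,W_j}$, and let $z'$ be a fresh standard Gaussian vector in $\R^h$. Define
\[
G'=G+\sum_j(z'_j-z_j)W_j,\qquad v'=v+\sum_j\sigma_j(z'_j-z_j)q_j,\qquad M'=[\,e_i\mid G'+e_iv'^T\,].
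\]
If $i$ is not good, put $M'=M$. In either case $\mathcal L(M')=\mathcal L(M)$.

Given $\mathcal L$ and $i$, the matrix $G'$ has the law of $G$, and the shift $v'-v$ is independent of $v$. Hence the total variation distance between the laws of $(\mathcal L,F,M')$ and $(\mathcal L,F,M)$ tends to zero as $\omega\to\infty$. The decoder thus succeeds on both matrices with probability at least $0.8-o(1)$.

\emph{The query.} For good $i$, set
\[
\tilde x=\sum_jz'_jq_j/\norm{z'}_2,\qquad b=\norm{G\tilde x}_p,\qquad x=(b-\ip{v,\tilde x},\ \tilde x).
\]
Then $Mx=G\tilde x+be_i$, so $\norm{Mx}_p=2^{1/p}b$. Also $M'x=G'\tilde x+(b+\theta)e_i$, where
\[
\theta=\ip{v'-v,\tilde x}\ge\sigma\norm{z'}_2-\sum_j\sigma_jz_jz'_j/\norm{z'}_2.
\]
The last sum is symmetric given $z'$, so $\theta\ge\sigma\norm{z'}_2$ with probability at least $\frac12$. Each of the bounds
\[
\norm{z'}_2\ge c'\sqrt d,\qquad\norm{z'-z}_2\le C\sqrt d,\qquad b\le Cn^{1/p}
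\]
holds with probability $0.99$, for suitable constants. The third uses that $\tilde x$ is a unit vector independent of $G$, given $\mathcal L$ and $i$. So with probability at least $0.9\cdot0.47>0.4$, the index is good and all four inequalities hold. For large $\omega$, this event intersects the event that the decoder succeeds on both matrices.

Since $p\ge2$, we have $\norm{G'\tilde x}_p\ge b-\norm{z'-z}_2$. By the power mean inequality, on the intersection,
\[
\kappa\ge\frac{\norm{M'x}_p}{\norm{Mx}_p}\ge\frac{\norm{G'\tilde x}_p+b+\theta}{2b}\ge1+\frac{\theta-\norm{z'-z}_2}{2b}.
\]
Taking $c$ small in $s\le cnd$ ensures $\sigma\ge2C/c'$. The right side is then $1+\Omega(\sigma\sqrt d/n^{1/p})$, as claimed.
\end{proof}

\section{$p$-norm with $1<p<2$}\label{sec:small}

In this section $r\ge d$ and $\Delta=d^{1/p}r^{1/p-1}$. Note that $\Delta\ge\sqrt{d/r}$.

\subsection{Algorithm}

Given $\zeta\in(0,1]$, set
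\[
T=(Cr^2/\zeta)^{\frac1{p-1}},\qquad\eta=T^{-1}\big(\zeta/(Cr^2)\big)^{\frac2{2-p}},\qquad R=\lceil100r^2/\eta^{2p}\rceil.
\]
Let $\theta$ be $p$-stable. Draw three independent matrices:
\begin{itemize}
\item a CountSketch $S\in\R^{R\times n}$;
\item $\Theta^-\in\R^{r\times R}$, with independent entries distributed as $\theta$ conditioned on $|\theta|\le T$;
\item $\Theta^+\in\R^{r\times n}$, with independent entries distributed as $\theta\mathbf 1_{|\theta|>T}$.
\end{itemize}
The sketch is $\Pi=\Theta^-S+\Theta^+$, and $N$ is a multiple of $\norm{\cdot}_1$. A column of $\Theta^+$ has $O(rT^{-p})=O(1)$ nonzero entries in expectation. So $\Pi M$ is computed in expected time $O(\nnz(M))+\poly(r/\zeta)$.

\subsection{Analysis}

\begin{theorem}\label{thm:small-upper}
Let $1<p<2$ and $r\ge Cd$. With $\zeta=1$, the matrix $\Pi$ is an embedding into $\ell_1^r$ with distortion $1+O(\Delta)$. It can be applied in expected time $O(\nnz(M))+\poly(r)$.
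\end{theorem}

\begin{lemma}\label{lem:coupling}
One can couple $\Pi$ with an $r\times n$ matrix $\Theta$ of independent $p$-stable entries so that, with probability $0.98$, $\norm{(\Pi-\Theta)y}_1\le\zeta\norm{y}_p$ for all $y\in E$.
\end{lemma}
\begin{proof}
Let $H=\{i:\norm{A^i}_2>\eta\}$, and let $A'$ be $A$ with the rows in $H$ set to zero. By Lemma~\ref{lem:lewis},
\[
|H|\le d/\eta^p,\qquad\norm{A'}_F^2\le\eta^{2-p}d,\qquad\norm{A}_F^2\le d^{2/p}.
\]
With probability $0.99$, $S$ hashes $H$ injectively. Given such an $S$, the entries of $\Theta^-S$ in the columns of $H$ are independent copies of the conditioned variable. Extend these columns by fresh copies to an $r\times n$ matrix $W$. For other $S$, draw all of $W$ afresh.

Let $\Theta$ agree with $\Theta^+$ where the latter is nonzero, and with $W$ elsewhere. Then $\Theta$ has independent $p$-stable entries. Let $W^+$ be the restriction of $W$ to the support of $\Theta^+$. When $H$ is hashed injectively,
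\[
(\Pi-\Theta)A=\Theta^-SA'-WA'+W^+A.
\]
Given $S$, each of $\Theta^-$, $W$ and $W^+$ has independent symmetric entries. Their variances are $O(T^{2-p})$, $O(T^{2-p})$ and $O(T^{2-2p})$ respectively. Also $\E\norm{SA'}_F^2=\norm{A'}_F^2$. The expected sum of the Euclidean norms of the rows on the right is therefore
\[
O\big(r(T\eta)^{1-p/2}\sqrt d+rT^{1-p}d^{1/p}\big)\le\zeta/100.
\]
The lemma follows from Markov's inequality and $\norm{x}_2\le\norm{Ax}_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small-upper}]
Let $X_1,\dots,X_r$ be the rows of $\Theta A$. Averaging over a Gaussian direction,
\[
\E\norm{X_1}_2=\sqrt{\pi/2}\;\E|\ip{X_1,g}|=\sqrt{\pi/2}\;\mu\,\E\norm{Ag}_p=O\Big(\big(\textstyle\sum_i\norm{A^i}_2^p\big)^{1/p}\Big)=O(d^{1/p}).
\]
By stability, $\sum_js_jX_j\sim r^{1/p}X_1$. Fact~\ref{fact:contraction} and Markov's inequality now give, with probability $0.99$,
\[
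\tfrac1r\norm{\Theta y}_1=(\mu\pm O(\Delta))\norm{y}_p\qquad\forall y\in E.
\]

For large $\Delta$ we need a separate bound on the contraction. If $\norm{Ax}_p=1$, the set $\{z:|\ip{z,x}|\ge1\}$ contains $X_j$ with probability $\Pr[|\theta|\ge1]=\Omega(1)$. These sets have VC dimension $O(d)$. So with probability $0.99$, their empirical frequencies are all within $O(\sqrt{d/r})$ of this value \cite[Theorem 8.3.23]{Vershynin}. As $r\ge Cd$, we get $\frac1r\norm{\Theta y}_1\ge c\norm{y}_p$ on $E$.

By Lemma~\ref{lem:coupling}, replacing $\Theta$ by $\Pi$ changes both estimates by at most $\norm{y}_p/r$. The distortion is thus at most $(\mu+O(\Delta))/\max\{c/2,\ \mu-O(\Delta)\}=1+O(\Delta)$.
\end{proof}

\begin{remark}
Since $\norm{\cdot}_q\le\norm{\cdot}_1$, Lemma~\ref{lem:coupling} also applies to the one-sided stable embedding into $\ell_q$ of \cite{LLW}. That paper asked for a sparse version, in order to remove a factor $d/\poly(\eps)$ multiplying $\nnz(M)$. The lemma removes this factor, at an additive cost of $\poly(d/\eps)$.
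\end{remark}

\subsection{A Matching Lower Bound}

\begin{theorem}\label{thm:small-lower}
Let $1<p<2$, $r\ge d$ and $n\ge Cr^{6/(2-p)}$. Every embedding with $r$ rows, into any seminormed space, has distortion $\kappa\ge1+c\Delta$.
\end{theorem}

The assumption $r\ge d$ loses nothing, since $\Pi$ must be injective on $E$.

\subsubsection{The Hard Distribution}

Let $t=(rd)^{1/p}$, so that $\Delta=t/r$, and let $h(u)=\min\{u,u^2\}$. Let $\xi_1,\dots,\xi_n\ge0$ be independent, with tail
\[
q(s)=\Pr[\xi_i>s]=\begin{cases}\min\{1,\ h(t/s)/(2rd)\},&0<s<t\sqrt n,\\ 0,&s\ge t\sqrt n.\end{cases}
\]
For $s\ge\frac12$ the minimum is attained by the second term. For $\lambda\ge1$, define the vector $y_\lambda$ and the number $a_\lambda$ by
\[
(y_\lambda)_i=\lambda g_i+\xi_ig'_i,\qquad a_\lambda^p=\E\norm{y_\lambda}_p^p.
\]

\begin{lemma}\label{lem:hard}
We have $a_1=\Theta(n^{1/p})$. For $0<\eps\le1$, the value $\lambda_1$ with $a_{\lambda_1}=(1+10\eps)a_1$ satisfies $\lambda_1-1=O(\eps)$.

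Fix also $c'>0$. If $\eps\ge c'\sqrt{d/r}$ and $C$ in Theorem~\ref{thm:small-lower} is large in terms of $c'$, then for each $\lambda\in[1,\lambda_1]$, we have $\norm{y_\lambda}_p=(1\pm\eps)a_\lambda$ except with probability $0.01/d$.
\end{lemma}
\begin{proof}
Integrating the tail gives $\E\xi_i^p\le\frac12\big(\frac p{p-1}+\frac p{2-p}\big)$. Now $a_\lambda^p=n\,\E|g_1|^p\,\E(\lambda^2+\xi_1^2)^{p/2}$, so $a_1^p=\Theta(n)$. The derivative of $a_\lambda^p$ is a constant times $n\lambda\,\E(\lambda^2+\xi_1^2)^{p/2-1}$. This is $\Omega(n)$ for $\lambda\ge1$, because $\xi_1=O(1)$ with probability at least $\frac12$. The bound on $\lambda_1$ follows.

Finally, $\E\xi_i^{2p}\le(t\sqrt n)^p\,\E\xi_i^p=O(rd\,n^{p/2})$. By Chebyshev's inequality for $\norm{y_\lambda}_p^p$, the failure probability is $O(rd\,n^{p/2-1}/\eps^2)=O_{c'}(r^2n^{p/2-1})$. This is at most $0.01/d$ by the assumption on $n$.
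\end{proof}

Write $F(y)=N(\Pi y)$, and say that $F$ \emph{errs} on $y$ if $F(y)\notin[\norm{y}_p,\kappa\norm{y}_p]$.

\begin{lemma}\label{lem:yao}
Given two distributions on $\R^n$, some realization of $F$ errs with probability at most $0.29/d$ under each of them.
\end{lemma}
\begin{proof}
Let $\delta_F$ be the error probability under one distribution. Applying \eqref{eq:def} to $d$ independent columns gives $\E[1-(1-\delta_F)^d]\le0.1$. So $(1-\delta_F)^d\ge\frac34$ with probability at least $0.6$, and then $\delta_F\le\log(4/3)/d$. The two events of probability at least $0.6$ intersect.
\end{proof}

Once $F$ is fixed, a change of basis lets us assume that $\Pi$ has at most $r$ rows and that they are orthonormal. Let $v_i$ be its columns, and let $\tau_i=\norm{v_i}_2^2$. Then $\sum_iv_iv_i^T=I$, $\tau_i\le1$ and $\sum_i\tau_i\le r$. The tail $q$ was chosen for the following inequality.

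\begin{lemma}\label{lem:sum}
Let $s_1,\dots,s_n\in[\frac12,\infty]$ be random variables with $\sum_i\E\,q(s_i)\le4/d$. Then $\E\sum_i\sqrt{\tau_i}/s_i\le10/\Delta$.
\end{lemma}
\begin{proof}
For $u\ge0$ we have $\sqrt{\tau_i}\,u\le\tau_i+h(u)$. So if $s_i<t\sqrt n$, then $\sqrt{\tau_i}/s_i\le(\tau_i+2rd\,q(s_i))/t$. The remaining indices contribute at most $\sum_i\sqrt{\tau_i}/(t\sqrt n)\le\sqrt r/t$. The expected total is at most $10r/t$.
\end{proof}

\subsubsection{Large Distortion}

We first show that
\begin{equation}\label{eq:large}
\kappa=\Omega(\Delta).
\end{equation}
Apply Lemma~\ref{lem:yao} to the laws of $y_1$ and $g$, and put $b=2\kappa a_1$. By Lemma~\ref{lem:hard} with $\eps=1$, we have $\Pr[F(y_1)>b]\le0.3/d$. The coordinates of $y_1$ are independent and symmetric, so L\'evy's inequality \cite[Proposition 2.3]{LT} gives
\[
\Pr\Big[\max_i|(y_1)_i|\,F(e_i)>b\Big]\le2\,\Pr[F(y_1)>b]\le0.6/d.
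\]
Let $s_i=b/F(e_i)\in(0,\infty]$. Since $(y_1)_i\sim\sqrt{1+\xi_i^2}\,g_i$ and $\Pr[|g_i|>\frac12]>0.6$, we have $s_i\ge\frac12$. Independence and $\Pr[|g_i|\ge1]>0.3$ give
\[
0.3\sum_iq(s_i)\le\sum_i\Pr[|(y_1)_i|>s_i]\le-\log(1-0.6/d)\le1/d.
\]
So Lemma~\ref{lem:sum} applies. Now $F(g)=F(\Pi^T\Pi g)$, and coordinate $i$ of $\Pi^T\Pi g$ has variance $\tau_i$. Therefore
\[
\E F(g)\le\sum_i\sqrt{\tau_i}\,F(e_i)\le10b/\Delta=O(\kappa n^{1/p}/\Delta).
\]
But $F(g)\ge\norm{g}_p=\Omega(n^{1/p})$ with constant probability. This proves \eqref{eq:large}.

\subsubsection{Distortion Close to One}

By \eqref{eq:large}, the theorem holds when $\Delta$ exceeds a large constant. Otherwise let $\eps=c'\Delta$, with $c'$ small enough that $\eps\le1/30$, and suppose $\kappa\le1+\eps$. We show that $\eps\ge c''\Delta$, with $c''>0$ independent of $c'$. This is a contradiction for $c'<c''$.

Let $a=a_1$, take $\lambda_1$ from Lemma~\ref{lem:hard}, and apply Lemma~\ref{lem:yao} to $y_1$ and $y_{\lambda_1}$. Each of the statements
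\begin{equation}\label{eq:window}
F(y_1)\le(1+3\eps)a,\qquad(1+8\eps)a\le F(y_{\lambda_1})\le(1+14\eps)a
\end{equation}
then fails with probability at most $0.3/d$. Define
\[
\Lambda(z)=\exp\Big(-\frac{(N(z)-(1+3\eps)a)_+}{\eps a}\Big),\qquad Q(\lambda,\xi)=\E_{g,g'}\,\Lambda(\Pi y_\lambda).
\]
Because $N$ is a seminorm, $\Lambda$ is even and log-concave. Hence $Q\in[0,1]$ is nonincreasing in $\lambda$ and in each $\xi_i$.

By \eqref{eq:window}, $\E Q(1,\xi)\ge0.7$ and $\E Q(\lambda_1,\xi)\le0.3+e^{-5}<0.31$. Put $c_0=e^{-11}/10$, and let $\mathcal G$ be the event $Q(\lambda_1,\xi)\ge c_0$. For $\xi$ outside $\mathcal G$, the second statement in \eqref{eq:window} fails with conditional probability at least $0.9$. Thus
\begin{equation}\label{eq:drop}
\Pr[\neg\mathcal G]\le\frac1{3d},\qquad
\E\big[\mathbf 1_{\mathcal G}\,(Q(1,\xi)-Q(\lambda_1,\xi))\big]\ge0.39-\frac13>0.05.
\end{equation}

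We will bound the rate at which $Q$ can fall. Fix $\lambda\in[1,\lambda_1]$ and put $c_1=c_0^3/72$. Let $\xi^{(i)}$ be $\xi$ with coordinate $i$ set to zero. Define the largest spike that coordinate $i$ tolerates:
\[
s_i=\begin{cases}\sup\{s\ge0:Q(\lambda,\xi^{(i)}+se_i)\ge c_1\},&\text{if }Q(\lambda,\xi^{(i)})\ge c_0,\\ \infty,&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:disjoint}
$\sum_i\E\,q(s_i)\le1/(3d)$.
\end{lemma}
\begin{proof}
Since $s_i$ is independent of $\xi_i$, we have $\E\,q(s_i)=\Pr[\xi_i>s_i]$. If $\xi_i>s_i$, then $Q(\lambda,\xi^{(i)})\ge c_0$ and $Q(\lambda,\xi)<c_1$. In particular $\mathcal G$ fails. By \eqref{eq:drop}, it suffices to show that the events $\{\xi_i>s_i\}$ are disjoint.

Suppose they occur for two indices $i\ne j$. Fix $\xi$, and let
\[
\rho(u,u')=\E\,\Lambda\Big(\lambda\Pi g+\sum_{l\ne i,j}\xi_lg'_lv_l+u\xi_iv_i+u'\xi_jv_j\Big).
\]
This function is even and log-concave. Its Gaussian averages along the two axes are $Q(\lambda,\xi^{(j)})$ and $Q(\lambda,\xi^{(i)})$, both at least $c_0$. Lemma~\ref{lem:logconcave}(2) gives $Q(\lambda,\xi)\ge c_1$, a contradiction.
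\end{proof}

\begin{lemma}\label{lem:derivative}
We always have $s_i\ge1$. On $\mathcal G$, we have $-\partial_\lambda Q(\lambda,\xi)\le O\big(\sum_i\sqrt{\tau_i}/s_i\big)$.
\end{lemma}
\begin{proof}
Fix $\xi$ and $i$. If $\tau_i=0$, then $s_i=\infty$ and coordinate $i$ plays no role. Otherwise decompose the standard Gaussian vector $\Pi g$ as $Z+(g_0/\sqrt{\tau_i})v_i$, where $Z\perp v_i$ and $g_0$ is a standard Gaussian independent of $Z$. Let
\[
\rho(u)=\E\,\Lambda\Big(\lambda Z+\sum_{l\ne i}\xi_lg'_lv_l+uv_i\Big).
\]
This is even and log-concave, and
\begin{equation}\label{eq:oned}
Q(\lambda,\xi^{(i)}+se_i)=\E\,\rho\Big(\sqrt{\lambda^2/\tau_i+s^2}\;g_0\Big).
\end{equation}
Changing $s$ from $0$ to $1$ at most doubles the variance in \eqref{eq:oned}. So it multiplies the Gaussian density by at least $1/\sqrt2$ at every point. As $c_0/\sqrt2\ge c_1$, this proves $s_i\ge1$.

Let $\varphi(z)=\E_{g,g'}\Lambda(\Pi y_\lambda+z)$. The heat equation and $\sum_iv_iv_i^T=I$ give
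\[
\partial_\lambda Q(\lambda,\xi)=\lambda\operatorname{tr}\nabla^2\varphi(0)=\lambda\sum_i\frac{d^2}{du^2}\varphi(uv_i)\Big|_{u=0}.
\]
Here $\varphi(uv_i)=\E\rho(u+\omega g_0)$, with $\omega=\sqrt{\lambda^2/\tau_i+\xi_i^2}\ge\lambda/\sqrt{\tau_i}$.

On $\mathcal G$, monotonicity gives $Q(\lambda,\xi^{(i)})\ge c_0$. So for every $0<s<s_i$, \eqref{eq:oned} implies $\E\rho(sg_0)\ge c_1$. Apply Lemma~\ref{lem:logconcave}(1) and let $s\to s_i$. The $i$-th second derivative is then at least $-O(\sqrt{\tau_i}/(\lambda s_i))$. Sum over $i$.
\end{proof}

Lemmas~\ref{lem:sum}, \ref{lem:disjoint} and~\ref{lem:derivative} give $\E[-\mathbf 1_{\mathcal G}\,\partial_\lambda Q]=O(1/\Delta)$ for every $\lambda\in[1,\lambda_1]$. Integrating over $\lambda$ and using \eqref{eq:drop},
\[
0.05\le(\lambda_1-1)\cdot O(1/\Delta)=O(\eps/\Delta).
\]
The constant here does not depend on $c'$. This completes the proof of Theorem~\ref{thm:small-lower}.\qed

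\section{Regression}

An embedding with distortion $1+\eps$ solves regression directly, with no later sampling stage.

\begin{theorem}\label{thm:regression}
Let $1<p<\infty$ with $p\ne2$, $M\in\R^{n\times(d-1)}$ and $b\in\R^n$. Let $(\Pi,N)$ be the embedding with distortion $1+\eps$ from Theorem~\ref{thm:big-upper} or~\ref{thm:small-upper}. With probability at least $0.9$, the following holds for all sets $\mathcal C\subseteq\R^{d-1}$ at once. Any minimizer $\hat x$ of $N(\Pi Mx-\Pi b)$ over $\mathcal C$ satisfies
\[
\norm{M\hat x-b}_p\le(1+\eps)\inf_{x\in\mathcal C}\norm{Mx-b}_p.
\]
\end{theorem}
\begin{proof}
Apply \eqref{eq:def} to $\bar M=[M,-b]$. For every $x\in\mathcal C$,
\[
\norm{M\hat x-b}_p\le N(\Pi(M\hat x-b))\le N(\Pi(Mx-b))\le(1+\eps)\norm{Mx-b}_p.\qedhere
\]
\end{proof}

The constraints may be chosen after the sketch has been formed. If $\mathcal C$ is convex, so is the sketched problem. For $1<p<2$ it is an $\ell_1$-regression problem with $O((d/\eps^p)^{1/(p-1)})$ rows, and hence a linear program when $\mathcal C$ is a polyhedron. In this range, the oblivious reduction to linear programming in \cite{WZ} loses a factor $\poly(d)$, while ours loses $1+\eps$.

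\section{Regression in the Distributed Setting}

Suppose that machine $i$ holds $\bar M_i\in\R^{n\times d}$, and that $\bar M=\sum_i\bar M_i$. This is the arbitrary partition model studied in \cite{LLW}. It includes the partition by rows considered in \cite{WZ}.

\paragraph{Algorithm.}
\begin{enumerate}
\item The machines and the server draw $(\Pi,N)$ from shared randomness.
\item Machine $i$ sends $\Pi\bar M_i$ to the server.
\item The server adds the messages and solves the problem in Theorem~\ref{thm:regression}.
\end{enumerate}

\paragraph{Analysis.}
Correctness follows from linearity and Theorem~\ref{thm:regression}. There is one round of communication. Machine $i$ forms its sketch in expected time $O(\nnz(\bar M_i))+\poly(d\eps^{-1}\log n)$. The number of real values it sends is
\[
O\big(n^{1-2/p}d\,(d/\eps^2+(\eps^{-1}\log n)^C)\big)\ \text{ for } p>2,\qquad
O\big((d/\eps)^{p/(p-1)}\big)\ \text{ for } 1<p<2.
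\]
Given access to $\Pi$, the same number of counters suffices for one pass over a stream of additive updates to $\bar M$. For $p>2$ and $(\eps^{-1}\log n)^C\le d\le\eps^2n^{2/p}$, Theorem~\ref{thm:big-lower} shows that this size is optimal up to a constant factor, among all linear sketches from which $\norm{\bar Mx}_p$ can be estimated for every $x$.

\end{document}
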